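# Well-posedness for rough solutions of the 3D nonlinear elastic wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equations of three-dimensional nonlinear elastodynamics are classically well posed for displacements in $H^s$, $s>\frac72$. Lower exponents have been reached only for special materials or under symmetry, because the two shear speeds of a strained solid split and cross. We show that the classical threshold can be lowered for every hyperelastic material. Under the Legendre–Hadamard condition alone, with arbitrary anisotropy and large strains, local well-posedness holds for $s>\frac72-\frac1{12}$. Near an isotropic state with distinct pressure and shear speeds, and near almost every anisotropic state, it holds for $s>\frac{10}3$. As in the work of Andersson and Zhang on the compressible Euler equations, we prove Strichartz estimates on short, frequency-dependent time intervals and sum them with a loss. Our short-time estimates do not require diagonalizing the variable-coefficient system.

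## 1. Introduction and Results

The motion of a homogeneous hyperelastic body filling $\mathbb R^3$ is governed by

$$
\partial_t^2u=\operatorname{div}DW(\nabla u),\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1). \tag{1.1}
$$

Here $u(t,x)\in\mathbb R^3$ is the displacement. The stored energy $W$ is smooth on an open set $\mathcal O\subset\mathbb R^{3\times3}$ containing $0$. Three waves travel in each direction, and their speeds depend on the strain. We first fix notation for these speeds.

### 1.1. Reductions and definitions

A *tensor* is a family $A=(A^{jk})_{1\le j,k\le3}$ of real $3\times3$ matrices with $(A^{jk})^T=A^{kj}$. Repeated indices are summed.

**Definition 1.1.** Let $\mathcal E$ be the open set of tensors such that $\mathcal A(\xi)=A^{jk}\xi_j\xi_k$ is positive definite for all $\xi\ne0$. For $A\in\mathcal E$, put
$$B(A,\xi)=\mathcal A(\xi)^{1/2},$$
and let $\mu_1\le\mu_2\le\mu_3$ be the eigenvalues of $B$.

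We assume throughout the Legendre–Hadamard condition: $D^2W(F)\in\mathcal E$ for $F\in\mathcal O$. Equation (1.1) reads

$$
L_Au=0,\qquad L_A=\partial_t^2-A^{jk}\partial_j\partial_k,\qquad A=D^2W(\nabla u). \tag{1.2}
$$

The matrix $B$ is smooth for $\xi\neq0$, but its eigenvalues are in general only Lipschitz.

Suppose that an eigenvalue has multiplicity exactly two at $(A_0,\xi_0)$. Nearby, the corresponding two-dimensional spectral subspace is smooth. We obtain an orthonormal frame for it by projecting two fixed vectors and applying the Gram–Schmidt process. In this frame $B$ acts as

$$
\bar\mu I+\begin{pmatrix}b_1&b_2\\ b_2&-b_1\end{pmatrix},\qquad\text{with eigenvalues }\ \bar\mu\pm|b|,\quad b=(b_1,b_2). \tag{1.3}
$$

The functions $\bar\mu$ and $b$ are smooth and semialgebraic in $(A,\xi)$, and homogeneous of degree one in $\xi$.

**Definition 1.2.** A tensor in $\mathcal E$ is *isotropic* if
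$$\mathcal A(\xi)=c_2^2|\xi|^2I+(c_1^2-c_2^2)\,\xi\otimes\xi,\qquad c_1,c_2>0.$$
It is *nondegenerate* if, at every $\xi\ne0$, each eigenvalue $\mu$ is either simple with $\nabla_\xi^2\mu\ne0$, or double with $\nabla_\xi b$ of rank two.

### 1.2. Previous results

Hughes, Kato and Marsden [11] proved that (1.1) is locally well posed in $H^s\times H^{s-1}$ for $s>\frac72$.

For a scalar equation $g^{\alpha\beta}(\partial u)\partial_\alpha\partial_\beta u=0$ in three dimensions, dispersion lowers this exponent. Bahouri–Chemin [7] and Tataru [19] reached $s>\frac{13}4$, Tataru [20] reached $s>\frac{19}6$, and Smith–Tataru [17] obtained the sharp range $s>3$. For compressible fluids, where one acoustic cone is coupled to transport, see Wang [21] and Andersson–Zhang [5].

For elastic waves, An, Chen and Yin [2] proved ill-posedness in $H^3$. The positive results all use additional structure.

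- Hidano and Zha [10] treat radial solutions.
- An, Chen and Yu [3] treat admissible harmonic materials, whose dynamics splits into two wave systems. They require regularity $H^{3+}$ for the divergence part and $H^{4+}$ for the curl part.
- Andersson–Kapitanski [4] and Zhang [22] treat incompressible neo-Hookean materials.

Liess [14, 15] proved decay estimates in the presence of crossing speeds for constant-coefficient crystal optics and for cubic crystals. Schippa and Schnaubelt [16] obtained Strichartz estimates, and improved well-posedness, for certain fully anisotropic Maxwell systems.

To my knowledge, $s>\frac72$ has remained the best result for (1.1) with general $W$. This is so even for small data and general isotropic materials.

### 1.3. Motivation

Andersson and Zhang [5] study a system with several speeds whose coefficients are too rough for the available lossless Strichartz estimates. They truncate in frequency, prove a strong estimate on intervals whose length is a negative power of the frequency, and sum over these intervals. This scheme goes back to [7, 19, 20] and to Ai–Ifrim–Tataru [1]. In [5], the short-time estimate rests on separating a scalar wave equation from the vorticity.

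No such separation is available for (1.1). An arbitrarily small strain can split the double shear speed of an isotropic solid. The resulting speeds cross in directions that depend on $(t,x)$, and the eigenvectors need not be continuous there.

The summation scheme, however, does not depend on how the short-time estimate is proved. We give two proofs that allow crossings. At frequency $\lambda$, the first works for every tensor on intervals of length $\lambda^{-1/2}$. The second works on the longer intervals of length $\lambda^{-1/3}$.

### 1.4. Statement of results

Write $\partial=(\partial_t,\nabla)$, $D=-i\nabla$, $u[t]=(u(t),\partial_tu(t))$ and $\mathcal H^s=H^s\times H^{s-1}$. Let $P_\lambda$, $\lambda=1,2,4,\dots$, be an inhomogeneous Littlewood–Paley decomposition. An unlabelled norm $\|\cdot\|$ is that of $L^2(\mathbb R^3)$.

**Theorem 1.1.** *Let $s>\frac72-\frac1{12}$, let $K\subset\mathcal O$ be compact, and let $R>0$. There are $T,M>0$ such that, whenever*

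$$
\|(u_0,u_1)\|_{\mathcal H^s}\le R,\qquad \nabla u_0(\mathbb R^3)\subset K, \tag{1.4}
$$

*problem (1.1) has a solution with $u[\cdot]\in C([0,T];\mathcal H^s)$ and with $\nabla u$ in a fixed compact subset of $\mathcal O$. It has the following properties.*

1. *It satisfies the energy estimate $\|u[t]\|_{\mathcal H^s}\le M\|u[0]\|_{\mathcal H^s}$.*
2. *It satisfies the Strichartz estimate $\|\nabla\partial u\|_{L^2_{[0,T]}L^\infty_x}\le M$.*
3. *It is unique among solutions in $C([0,T];\mathcal H^s)$ with $\nabla\partial u\in L^1_tL^\infty_x$ and with $\nabla u$ in a compact subset of $\mathcal O$.*
4. *The map $u[0]\mapsto u[\cdot]$ is continuous from the set (1.4) to $C([0,T];\mathcal H^s)$.*

**Theorem 1.2.** *There is an open set $\mathcal G\subset\mathcal E$ that contains all nondegenerate tensors and all isotropic tensors with $c_1\ne c_2$, such that $\mathcal E\setminus\mathcal G$ has measure zero and the following holds. If $D^2W(K)\subset\mathcal G$, then the conclusions of Theorem 1.1 hold for every $s>\frac{10}3$.*

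**Remark 1.1.** Suppose that $D^2W(0)$ is isotropic with $c_1>c_2$, as in the usual elastic wave system. Then Theorem 1.2 applies whenever $\|\nabla u_0\|_{L^\infty}$ is small. The $\mathcal H^s$ norm may be large, and there is no condition on the higher derivatives of $W$.

**Remark 1.2.** We do not claim that either exponent is optimal.

Both theorems follow from a linear estimate.

**Theorem 1.3.** *Let $\mathcal K\subset\mathcal E$ be compact and $T\le1$. Let $A:[0,T]\times\mathbb R^3\to\mathcal K$ be smooth with bounded derivatives, and assume*

$$
\|\partial A\|_{L^1_tL^\infty_x}\le1,\qquad \|A\|_{L^\infty_tC^{1/2}_x}\le M_0. \tag{1.5}
$$

*Then, with $\delta=\frac1{12}$,*

$$
\|\partial P_\lambda f\|_{L^2_tL^\infty_x}\le C\lambda^{\frac32-\delta}\Big(\|\partial P_\lambda f\|_{L^\infty_tL^2_x}+\|L_AP_\lambda f\|_{L^1_tL^2_x}\Big). \tag{1.6}
$$

*If $\mathcal K\subset\mathcal G$, then (1.6) holds for every $\delta<\frac16$. The constant depends only on $\mathcal K$, $M_0$ and $\delta$.*

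### 1.5. Overview of the proofs

- *Step 1: Energy estimates.* All Sobolev norms are controlled by $\|\nabla\partial u\|_{L^1_tL^\infty_x}$. A bootstrap argument therefore reduces the nonlinear results to Theorem 1.3.
- *Step 2: Arbitrary tensors.* On intervals of length $\lambda^{-1/2}$ we freeze the coefficients. Decay then depends on the area of a sublevel set of a sextic polynomial. Ellipticity prevents this set from containing long segments, which gives the decay rate $t^{-1/3}$.
- *Step 3: Wave packets.* On intervals of length $\lambda^{-1/3}$, a wave packet approximately keeps both its spatial and its temporal frequency. The latter limits the transfer of energy between branches. One commutator with a corrected position operator then locates the packet, up to an error that grows near a crossing.
- *Step 4: Summing the packets.* For tensors in $\mathcal G$, integrating this error over all directions costs only logarithms. The bound stays uniform as the splitting of the shear speeds tends to zero. This gives the decay rate $t^{-1/2+}$.

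### 1.6. Organization of the paper

Section 2 contains preliminary lemmas and Section 3 the energy estimates. Section 4 proves existence, assuming Theorem 1.3. Section 5 studies the wave speeds and defines $\mathcal G$. Sections 6 and 7 prove Theorem 1.3. Section 8 proves continuous dependence.

## 2. Preliminaries

### 2.1. Commutator estimates

We use the standard commutator and composition estimates [8, Lemma 2.100 and Theorem 2.87]. If $A=D^2W(\nabla u)$, $\nabla u$ lies in a compact subset of $\mathcal O$, and $r>3$, then

$$
\Big(\sum_\lambda\lambda^{2r-2}\big\|[P_\lambda,A^{jk}]\partial_j\partial_ku\big\|^2\Big)^{1/2}\lesssim\|\nabla^2u\|_{L^\infty}\|u\|_{H^r}. \tag{2.1}
$$

Fix $\lambda\ge1$. A matrix symbol $a(x,\xi)$ supported in $|\xi|\le32\lambda$ has *size* $m(x)$ if $|\partial_\xi^\gamma a|\le C_\gamma m(x)\lambda^{-|\gamma|}$ for all $\gamma$. Integration by parts bounds the kernel of $a(x,D)$ by

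$$
C_N\,m(x)\,\lambda^3(1+\lambda|x-x'|)^{-N}. \tag{2.2}
$$

The same bound holds for the Weyl quantization $a^w$, with $m(\frac{x+x'}2)$ in place of $m(x)$.

**Lemma 2.1.** *Let $a_1,a_2$ have size $1$. Suppose that $a_2(x,\cdot)-a_2(x',\cdot)$ has size $\kappa|x-x'|^\vartheta$, where $0<\vartheta\le1$. Then*
$$a_1(x,D)a_2(x,D)-(a_1a_2)(x,D)\qquad\text{and}\qquad a_2^w-a_2(x,D)$$
*have norm $O(\kappa\lambda^{-\vartheta})$ on $L^p$, $1\le p\le\infty$.*

*Proof.* Let $k_i(x,x-x')$ be the kernel of $a_i(x,D)$. The first operator has kernel
$$\int k_1(x,x-z)\big[k_2(z,z-x')-k_2(x,z-x')\big]\,dz.$$
The second has kernel $k_2(\frac{x+x'}2,x-x')-k_2(x,x-x')$. Apply (2.2) and Young's inequality. ∎

### 2.2. Reduction to a first-order system

For $i=1,2,4$, choose a real radial cutoff $\chi_i$ that equals $1$ for $2^{-i}\le|\xi|\le2^i$ and is supported in $2^{-i-1}<|\xi|<2^{i+1}$. For $A$ as in Theorem 1.3, set

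$$
\beta(t)=\|\partial A(t)\|_{L^\infty},\qquad a(t,x,\xi)=\chi_4(\xi/\lambda)B(A(t,x),\xi).
$$

**Lemma 2.2.** *Let $\lambda$ be large, depending on $\mathcal K$ and $M_0$. Let $f$ be real, with Fourier support in $\lambda/2\le|\xi|\le2\lambda$. Then $V=\partial_tf-i\chi_1(D/\lambda)a(t,x,D)f$ satisfies*

$$
\|V\|\lesssim\|\partial f\|,\qquad\|\partial f\|_{L^\infty}\lesssim\|V\|_{L^\infty},\qquad
\|(\partial_t+ia(t,x,D))V\|\lesssim\|L_Af\|+\beta\|\partial f\|.
$$

*Proof.* The first bound follows from (2.2).

Write $a$ and $\chi_1$ for the operators. Both preserve real functions, because their symbols are real and even in $\xi$. Hence $\partial_tf=\operatorname{Re}V$ and $\chi_1af=-\operatorname{Im}V$. Apply the operator with symbol $\chi_4(\xi/\lambda)B^{-1}$ to the latter identity. Lemma 2.1 with $\vartheta=\frac12$ gives
$$\|f\|_{L^\infty}\lesssim\lambda^{-1}\|V\|_{L^\infty}+\lambda^{-1/2}\|f\|_{L^\infty}.$$
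This proves the second bound.

Finally,
$$(\partial_t+ia)V=\partial_t^2f+a\chi_1af+i(a-\chi_1a)\partial_tf-i\chi_1(\partial_ta)f.$$
Since $B^2=\mathcal A$, Lemma 2.1 with $\vartheta=1$ shows that this equals $L_Af+O_{L^2}(\beta\|\partial f\|)$. ∎

### 2.3. Useful lemmas

We use the following standard facts about a fixed semialgebraic family of sets or functions. The first two follow from cell decomposition [6, Chapters 3 and 7], and the third follows from the first by Crofton's formula. All bounds are uniform in the parameters of the family.

- **(S1)** Each set has $O(1)$ connected components. Each function of one variable has $O(1)$ intervals of monotonicity.
- **(S2)** Up to a null set, each bounded planar set is a union of $O(1)$ cells $\{x\in J,\ g(x)<y<g(x)+w(x)\}$ contained in it. Here $J$ is an interval, $g\in C^1$, and $g'$ and $w$ are monotone.
- **(S3)** Each planar set of dimension at most one has length $O(m)$ inside any disc of radius $m$.

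By (S1), uniformly bounded $C^1$ functions $g$ of one variable in such a family satisfy

$$
\int\frac{|g'|}{|g|+h}\lesssim\log\frac1h,\qquad0<h\le\tfrac12. \tag{2.3}
$$

**Lemma 2.3.** *Let $E\subset[-1,1]^2$ belong to a fixed semialgebraic family. If $E$ contains no segment of length $\ell$, then $|E|\lesssim\ell^2$.*

*Proof.* Consider one cell from (S2). Vertical segments show that $w\le\ell$.

For $k\ge0$, the set $J_k=\{2^k\le1+|g'|<2^{k+1}\}$ consists of at most two intervals. Cut each into pieces of length $\ell_k=2^{1-k}\ell$, with at most one shorter piece.

Over a full piece $J'$, a tangent line to the graph of $g$ has length greater than $\ell$. It differs from $g$ by at most $\ell_k\operatorname{osc}_{J'}g'$. This segment, translated upward by $\frac12\inf_{J'}w$, cannot lie in the cell. Therefore
$$\inf_{J'}w\le2\ell_k\operatorname{osc}_{J'}g'.$$
Since $w$ and $g'$ are monotone,
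$$\int_{J_k}w\lesssim\ell_k\Big(\ell+\sum_{J'}\inf_{J'}w\Big)\lesssim\ell_k(\ell+2^k\ell_k)\lesssim2^{-k}\ell^2.$$
Summing over $k$ proves the lemma. ∎

## 3. Energy estimates

### 3.1. Energy estimates for smooth solutions

Suppose that $A(x)$ takes values in a compact set $\mathcal K\subset\mathcal E$ and belongs to $C^{1/2}$. Gårding's inequality states that

$$
\int A^{jk}\partial_kf\cdot\partial_jf\,dx\ge c_0\|\nabla f\|^2-C_0\|f\|^2. \tag{3.1}
$$

Here $c_0>0$ depends only on $\mathcal K$, while $C_0$ depends also on $\|A\|_{C^{1/2}}$.

Assume that (3.1) holds for $0\le t\le T\le1$, and set
$$E=\|\partial_tf\|^2+\int A^{jk}\partial_kf\cdot\partial_jf\,dx+(C_0+1)\|f\|^2.$$
Integration by parts gives $E'\lesssim(1+\beta)E+E^{1/2}\|L_Af\|$. Hence

$$
\|f[t]\|_{\mathcal H^1}\le Ce^{C\int_0^t\beta}\Big(\|f[0]\|_{\mathcal H^1}+\int_0^t\|L_Af\|\Big). \tag{3.2}
$$

Fix a compact neighbourhood $K'\subset\mathcal O$ of $K$. For Theorem 1.2, choose it so that $D^2W(K')\subset\mathcal G$. A *smooth solution* is one in $C^\infty([0,T];H^\infty)$.

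**Proposition 3.1.** *There is $\varepsilon_1>0$, depending only on $W,K,K'$, with the following property. Let $u$ be a smooth solution on $[0,T]$, $T\le1$, that satisfies (1.4) with $s>3$ and*

$$
\|\nabla\partial u\|_{L^1_tL^\infty_x}\le\varepsilon_1. \tag{3.3}
$$

*Then $\nabla u\in K'$ and $\|\partial A\|_{L^1_tL^\infty_x}\le1$. Moreover, for $r\ge s$,*

$$
\|u[\cdot]\|_{L^\infty_t\mathcal H^r}+\sup_\lambda\lambda^{r-1}\|L_AP_\lambda u\|_{L^1_tL^2_x}\le C_{r,R}\|u[0]\|_{\mathcal H^r}. \tag{3.4}
$$

*Proof.* By (3.3), $|\nabla u(t)-\nabla u_0|\le\varepsilon_1$ and $\int\beta\lesssim\varepsilon_1$. This gives the first two claims.

Since $H^{s-1}\subset C^{1/2}$, inequality (3.1) holds at $t=0$ with $C_0=C_0(R)$. Also $|A(t)-A(0)|\lesssim\varepsilon_1$. For small $\varepsilon_1$, (3.1) therefore holds on $[0,T]$ with constants $c_0/2$ and $C_0$.

We have $L_AP_\lambda u=[P_\lambda,A^{jk}]\partial_j\partial_ku$. Apply (3.2) to $P_\lambda u$, sum in $\lambda$ using (2.1), and use Gronwall's inequality. This bounds the first term in (3.4). The second is then bounded by (2.1). ∎

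### 3.2. Uniqueness of the solution

Let $u$ and $\tilde u$ belong to the class in Theorem 1.1(3), and let $A=D^2W(\nabla u)$. Then
$$|L_A(u-\tilde u)|\lesssim|\nabla^2\tilde u|\,|\nabla(u-\tilde u)|.$$
By (3.2) and Gronwall's inequality,

$$
\|(u-\tilde u)[t]\|_{\mathcal H^1}\le C\|(u-\tilde u)[0]\|_{\mathcal H^1}. \tag{3.5}
$$

The constant depends only on the bounds that define the class. This proves uniqueness.

## 4. Proof of Theorems 1.1 and 1.2: existence

In this section $s$ and $K$ are as in either theorem. The assertions about $\mathcal G$ are proved in Proposition 5.2.

### 4.1. A reduction to smooth data

**Proposition 4.1.** *There are $T,M>0$ such that all $H^\infty$ data satisfying (1.4) produce a smooth solution on $[0,T]$. This solution satisfies (3.3), (3.4) and $\|\nabla\partial u\|_{L^2_tL^\infty_x}\le M$.*

*Proof of existence by Proposition 4.1.* We use frequency envelopes, as introduced by Tao [18]. Enlarge $K$ slightly. For dyadic $N\ge N_0$, with $N_0$ independent of the data, let $u^N$ be the solution with data $P_{\le N}u[0]$. Put
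$$d_N=\sum_\lambda\min(\lambda/N,N/\lambda)^{1/2}\|P_\lambda u[0]\|_{\mathcal H^s}.$$
Then $\|(d_N)\|_{\ell^2}\lesssim\|u[0]\|_{\mathcal H^s}$. By (3.4) and (3.5),
$$\|u^N[t]\|_{\mathcal H^{s+1}}\lesssim Nd_N,\qquad\|(u^{2N}-u^N)[t]\|_{\mathcal H^1}\lesssim N^{1-s}d_N.$$
It follows that
$$\|P_\lambda(u^{2N}-u^N)[t]\|_{\mathcal H^s}\lesssim\min(\lambda/N,N/\lambda)\,d_N.$$
By Young's inequality for sequences, $u^N[\cdot]$ converges in $C([0,T];\mathcal H^s)$. Its limit satisfies

$$
\sup_t\|(u-u^N)[t]\|_{\mathcal H^s}^2\lesssim\sum_{N'\ge N}d_{N'}^2. \tag{4.1}
$$

The limit solves (1.1) and inherits the energy and Strichartz bounds. ∎

### 4.2. A bootstrap argument

*Proof of Proposition 4.1 by Theorem 1.3.* By the classical theory [11], a smooth solution exists locally. It continues as long as its $\mathcal H^4$ norm stays bounded and $\nabla u$ stays in a compact subset of $\mathcal O$.

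Suppose that (3.3) holds on $[0,T]$. By Proposition 3.1, $A$ satisfies (1.5), with $\mathcal K=D^2W(K')$ and $M_0=M_0(R)$. Choose $\delta>\frac72-s$ for which (1.6) holds. Then (3.4) gives
$$\|\nabla\partial u\|_{L^2_tL^\infty_x}\le C(R)\sum_\lambda\lambda^{\frac52-\delta}\lambda^{1-s}\le M.$$
If $T^{1/2}M\le\varepsilon_1/2$, this improves (3.3) by a factor of two. By continuity and Proposition 3.1, the solution exists and satisfies (3.3) up to this time. ∎

## 5. Geometry of the characteristic surface

In this section the tensors are constant.

### 5.1. A sublevel estimate for arbitrary tensors

**Proposition 5.1.** *Uniformly for $A$ in a compact subset of $\mathcal E$, $v\in\mathbb R^3$ and $0<\varepsilon\le1$,*
$$\big|\{\xi\in S^2:|\mu_j(\xi)-v\cdot\xi|\le\varepsilon\}\big|\lesssim\varepsilon^{1/3}.$$

*Proof.* Consider the homogeneous sextic
$$q(\xi)=\det\big(\mathcal A(\xi)-(v\cdot\xi)^2I\big).$$
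On the set in question, $|v\cdot\xi|\lesssim1$, and hence $|q|\lesssim\varepsilon$. We project radially onto the faces of a cube. It then suffices to bound the area of
$$E=\{\eta\in[-1,1]^2:|q(\eta,1)|\le C\varepsilon\}.$$

Suppose that $E$ contains a segment of length $\ell$. The restriction of $q$ to the line through this segment, parametrized by arclength from an endpoint, has coefficients $O(\varepsilon\ell^{-6})$. By homogeneity, $|q|\lesssim\varepsilon\ell^{-6}$ on the unit circle of the plane spanned by that line.

This circle contains a vector orthogonal to $v$. At that vector, $q=\det\mathcal A\gtrsim1$. Thus $\ell\lesssim\varepsilon^{1/6}$, and Lemma 2.3 gives $|E|\lesssim\varepsilon^{1/3}$. ∎

### 5.2. A weighted estimate near crossings

Let $0<h\le\frac12$, and let $\mu_j$ be differentiable at $\zeta$. Write $B=B(A,\zeta)$. Define $\omega_j(\zeta)$ as the least $\omega\ge1$ for which there are matrices $C_k,C_k',E_k$ of norm at most $\omega$ such that

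$$
\partial_kB-(\partial_k\mu_j)I=(B-\mu_j)C_k+C_k'(B-\mu_j)+hE_k,\qquad k=1,2,3. \tag{5.1}
$$

In Section 7, $h\omega_j$ will be the uncertainty in the velocity of a wave packet.

**Definition 5.1.** Let $\mathcal G$ be the set of tensors in $\mathcal E$ that have a neighbourhood on which

$$
\int_{\{\frac1{16}\le|\zeta|\le16,\ |\nabla\mu_j(\zeta)-v|\le m\}}\omega_j(\zeta)\,d\zeta\le Cm\log\frac1h \tag{5.2}
$$

holds with one constant, for all $j$, all $v\in\mathbb R^3$, all $0<h\le\frac12$ and all $m\ge h$.

The set $\mathcal G$ is open, and (5.2) is uniform on its compact subsets.

**Proposition 5.2.** *The set $\mathcal G$ contains all nondegenerate tensors and all isotropic tensors with $c_1\ne c_2$. Almost every tensor in $\mathcal E$ is nondegenerate.*

*Proof.* Let $A_0$ be a tensor of either kind. By compactness it suffices to work near one point $(A_0,\zeta_0)$. Rotate so that $\zeta_0$ lies on the third axis, and write $\zeta=(\eta,\zeta_3)$. We regard $A$ and $\zeta_3$ as parameters, drop the index $j$, and write $\nabla=\nabla_\eta$. It is enough to prove, for some small fixed $r_0$ and all $v\in\mathbb R^2$, that

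$$
\int_{E_m}\omega\,d\eta\lesssim m\log\frac1h,\qquad E_m=\{|\eta|<r_0:|\nabla\mu-v|\le m\}. \tag{5.3}
$$

**Step 1: The weight.** Write (5.1) in an orthonormal eigenbasis of $B$. The $(i,l)$ entry of the left side can be assigned to $C_k$, $C_k'$ or $E_k$, after division by $\mu_i-\mu$, $\mu_l-\mu$ or $h$, respectively. Wherever $\mu$ is simple, its own diagonal entry vanishes, by first-order perturbation theory. In particular, $\omega\lesssim1$ if $\mu$ is simple at $(A_0,\zeta_0)$.

If $\mu$ is double there, use (1.3). Entries involving the third eigenvector cost $O(1)$. The other entries are $O(|\nabla_\zeta b|+|b|)$, because derivatives of the frame enter only through a commutator with the block (1.3). The gap within this block is $2|b|$. Homogeneity gives $|\nabla_\zeta b|\lesssim|\nabla b|+|b|$. Therefore, almost everywhere,

$$
\omega\lesssim1+\frac{|\nabla b|}{|b|+h}. \tag{5.4}
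$$

Here we also used that $\nabla b=0$ and $\nabla\mu=\nabla\bar\mu$ almost everywhere on $\{b=0\}$.

Let $n_\theta=(\cos\theta,\sin\theta)$ and $n_\theta^\perp=\partial_\theta n_\theta$. For the branch $\mu=\bar\mu\pm|b|$, define $\theta(\eta)$ on $\{b\ne0\}$ by $b=\pm|b|n_\theta$. Put $\Phi_\theta=\bar\mu+n_\theta\cdot b$. Then

$$
\nabla\mu(\eta)=(\nabla\Phi_\theta)(\eta)\big|_{\theta=\theta(\eta)},\qquad|b|\,|\nabla\theta|=|n_\theta^\perp\cdot\nabla b|. \tag{5.5}
$$

The notation $n\cdot\nabla b$ means $n_1\nabla b_1+n_2\nabla b_2$.

**Step 2: Simple eigenvalues.** For both kinds of tensor, some second derivative of $\mu$ in $\eta$ is bounded away from zero near $(A_0,\zeta_0)$. Hence $|E_m|\lesssim m$, and (5.3) follows.

**Step 3: Double eigenvalues of a nondegenerate tensor.** The map $\eta\mapsto b$ is a local diffeomorphism, uniformly in the parameters. Use $r=|b|$ and $\theta$ as coordinates, so that $d\eta\simeq r\,dr\,d\theta$.

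By (5.5), $\partial_\theta\nabla\mu=n_\theta^\perp\cdot\nabla b+O(r)$, which has length $\gtrsim1$. Also $\partial_\theta^2\nabla\mu=O(1)$. Thus, for each $r$, the angles belonging to $E_m$ have measure $O(m)$. Since $\omega\lesssim1/r$, this proves (5.3).

**Step 4: The shear eigenvalues near an isotropic tensor.** At $A_0$ we have $b\equiv0$ and $\bar\mu=c_2|\zeta|$. Hence, for $A$ near $A_0$,

$$
\nabla^2\Phi_\theta\ge cI\qquad\text{for }|\eta|<2r_0\text{ and all }\theta. \tag{5.6}
$$

The same bound holds for $\bar\mu$, so the set $E_m\cap\{b=0\}$ contributes $O(m)$ to (5.3). We discard it.

Apply (2.3) to each component of $b$ along coordinate lines. For every disc $Q$ of radius $O(m)$, this gives

$$
\int_{Q\cap\{|\eta|<r_0\}}\omega\,d\eta\lesssim m\log\frac1h. \tag{5.7}
$$

We may therefore assume that $m$ is small.

Let $\Theta$ be the set of angles for which $\nabla\Phi_\theta=v$ has a solution $\gamma(\theta)$ in $\{|\eta|<2r_0\}$. By (5.6), this solution is unique, $\Theta$ is open, and $\gamma$ is smooth. Moreover,

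$$
\eta\in E_m\quad\Longrightarrow\quad\theta(\eta)\in\Theta\ \text{ and }\ |\eta-\gamma(\theta(\eta))|\lesssim m. \tag{5.8}
$$

Define $k(\theta)=n_\theta^\perp\cdot\nabla b(\gamma(\theta))$. Both $\gamma$ and $k$ are semialgebraic in $(n_\theta,A,\zeta_3,v)$. Differentiating $\nabla\Phi_\theta(\gamma)=v$ gives $\nabla^2\Phi_\theta\,\gamma'=-k$. Differentiating $k$ then gives $k'=-n_\theta\cdot\nabla b(\gamma)+O(|k|)$. Thus

$$
|\gamma'|\lesssim|k|\lesssim1,\qquad|\nabla b(\gamma)|\lesssim|k|+|k'|. \tag{5.9}
$$

By (S1), $\gamma$ consists of $O(1)$ arcs of bounded length. So (5.8) implies $|E_m|\lesssim m$.

To estimate the second term in (5.4), fix a large constant $C_1$ and split $\Theta$ into
$$\Theta_1=\{|k|\le C_1m\},\qquad\Theta_2=\{|k|>C_1m\}.$$

The set $\Theta_1$ has $O(1)$ components. On each of them $\gamma$ moves by $O(m)$. The corresponding part of $E_m$ is therefore covered by $O(1)$ discs of radius $O(m)$, and (5.7) applies.

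Now let $\eta\in E_m$ with $\theta(\eta)\in\Theta_2$. By (5.5), (5.8) and (5.9),
$$|b|\,|\nabla\theta|\ge\tfrac12|k|,\qquad|\nabla b(\eta)|\lesssim|k|+|k'|.$$
Hence
$$\frac{|\nabla b|}{|b|}\lesssim\Big(1+\frac{|k'|}{|k|}\Big)|\nabla\theta|.$$
On this part of $E_m$ we have $\nabla\theta\ne0$. Each level set of $\theta$ is thus semialgebraic of dimension at most one, and by (5.8) it lies in a disc of radius $O(m)$. By (S3), its length is $O(m)$. The coarea formula and (2.3) bound the remaining integral by
$$Cm\int_{\Theta_2}\Big(1+\frac{|k'|}{|k|}\Big)d\theta\lesssim m\log\frac1m\le m\log\frac1h.$$
This proves (5.3).

**Step 5: Genericity.** In the chart $\xi=(\eta,1)$, the symbol $\mathcal A$ is an arbitrary quadratic polynomial with symmetric matrix coefficients, subject only to an open condition. Taking the square root is a diffeomorphism on jets with positive definite value. Hence, for fixed $\eta$, the map from $A$ to the 2-jet of $B$ at $\eta$ is a submersion.

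In the space of 2-jets:

- a triple eigenvalue has codimension five;
- a double eigenvalue with $\det\nabla b=0$ has codimension three;
- a simple eigenvalue with $\nabla^2\mu=0$ has codimension three.

Since $\eta$ has two components, the tensors that fail to be nondegenerate form a semialgebraic set of positive codimension. ∎

## 6. Strichartz estimates

We now prove Theorem 1.3. Bounded frequencies are covered by Bernstein's inequality, so let $\lambda$ be large. By Lemma 2.2, it suffices to show that

$$
\|V\|_{L^2_tL^\infty_x}^2\lesssim\lambda^{3-2\delta} \tag{6.1}
$$

whenever $V=\chi_2(D/\lambda)V$ and

$$
\|V\|_{L^\infty_tL^2_x}+\|F\|_{L^1_tL^2_x}\le1,\qquad F=(\partial_t+ia(t,x,D))V.
$$

For $0<\rho\le1$, condition (1.5) lets us divide $[0,T]$ into $O(\rho^{-1})$ intervals $I$ with

$$
\int_I(1+\beta)\,dt\le\rho. \tag{6.2}
$$

We use the following form of the $TT^*$ argument. Let $S(t,s)$ be a unitary propagator on $I$, and suppose that for some $0<\sigma<1$,

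$$
\|\chi_2(D/\lambda)S(t,s)\chi_2(D/\lambda)\|_{L^1\to L^\infty}\lesssim\lambda^3(1+\lambda|t-s|)^{-\sigma}. \tag{6.3}
$$

Then Schur's test in time gives

$$
\|\chi_2(D/\lambda)S(\cdot,s)f\|_{L^2_IL^\infty_x}^2\lesssim\lambda^3\rho(\lambda\rho)^{-\sigma}\|f\|^2. \tag{6.4}
$$

Sources in $L^1_IL^2_x$ are included by Duhamel's formula and Minkowski's inequality.

### 6.1. Arbitrary tensors

For a constant tensor, the propagator is $e^{-itB(D)}$. The spectral projections of $B$ are constant along rays. We may therefore integrate by parts in $|\xi|$ without differentiating them. With $v=x/t$, the kernel of $\chi_2(D/\lambda)^2e^{-itB(D)}$ is bounded by
$$C\lambda^3\sum_j\int_{S^2}\big(1+\lambda|t|\,|\mu_j(\xi)-v\cdot\xi|\big)^{-2}\,dS(\xi).$$
By Proposition 5.1, (6.3) holds with $\sigma=\frac13$, uniformly on $\mathcal K$.

Take $\rho=\lambda^{-1/2}$ and an interval $I$ satisfying (6.2), with left endpoint $t_I$. Let $\sum_\nu\psi_\nu=1$ be a smooth partition of unity at scale $\rho$, with centres $x_\nu\in\rho\mathbb Z^3$. Put $a_\nu(\xi)=a(t_I,x_\nu,\xi)$. Then
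$$(\partial_t+ia_\nu(D))(\psi_\nu V)=\psi_\nu F+G_\nu,$$
where
$$G_\nu=i\psi_\nu\big(a_\nu(D)-a(t,x,D)\big)V+i[a_\nu(D),\psi_\nu]V.$$

On the support of $\psi_\nu$,
$$|A(t,x)-A(t_I,x_\nu)|\lesssim\rho(1+\beta(t)).$$
Also $|\nabla\psi_\nu|\lesssim\rho^{-1}$ and $\lambda\rho=\rho^{-1}$. By (2.2),
$$|G_\nu(x)|\lesssim\frac{1+\beta(t)}{\rho}\Big(1+\frac{|x-x_\nu|}\rho\Big)^{-2}\int\frac{\lambda^3|V(x')|}{(1+\lambda|x-x'|)^4}\,dx'.$$
Together with (6.2), this gives
$$\int_I\Big(\sum_\nu\|G_\nu\|^2\Big)^{1/2}dt\lesssim1.$$

The kernel of $\chi_2(D/\lambda)$ has negligible $L^2$ norm outside the ball of radius $\rho$. Hence
$$\|V\|_{L^\infty}^2\lesssim\sum_\nu\|\chi_2(D/\lambda)(\psi_\nu V)\|_{L^\infty}^2+\|V\|^2.$$
Apply (6.4) to each $\psi_\nu V$ and sum in $\nu$. We obtain
$$\|V\|_{L^2_IL^\infty_x}^2\lesssim\lambda^3\rho(\lambda\rho)^{-1/3}=\rho\,\lambda^{3-1/6}.$$
Summing over the $O(\rho^{-1})$ intervals proves (6.1) with $\delta=\frac1{12}$.

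### 6.2. Tensors in $\mathcal G$

Now take $\rho=\lambda^{-1/3}$. Let $\tilde A$ be a spatial mollification of $A$ at scale $\lambda^{-2/3}$, with a nonnegative kernel in $C_c^\infty$. By (1.5), $\tilde A$ takes values in a fixed compact subset of $\mathcal G$ when $\lambda$ is large. Set

$$
p(t,x,\xi)=\chi_4(\xi/\lambda)B(\tilde A(t,x),\xi),\qquad H(t)=p^w.
$$

The operator $H(t)$ is bounded and self-adjoint. Let $S(t,s)$ be the unitary propagator of $\partial_t+iH$.

**Proposition 6.1.** *If $I$ satisfies (6.2) with $\rho=\lambda^{-1/3}$, then $S$ satisfies (6.3) on $I$ for every $\sigma<\frac12$.*

*Proof of (6.1) by Proposition 6.1.* We have $|A-\tilde A|\lesssim\lambda^{-2/3}\beta$. By (2.2) and Lemma 2.1,
$$\|H-a(t,x,D)\|_{L^2\to L^2}\lesssim\lambda^{1/3}\beta(t).$$
Hence $\|(\partial_t+iH)V\|_{L^1_IL^2_x}\lesssim1$. Apply (6.4) and sum over the intervals. This gives
$$\|V\|_{L^2_tL^\infty_x}^2\lesssim\lambda^{3-2\sigma/3},$$
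which is (6.1) with $\delta=\sigma/3$. ∎

## 7. The proof of Proposition 6.1

The use of commuting operators to prove dispersive estimates follows Klainerman [12]. The scales $\lambda^{-1/3}$ in time and $\lambda^{2/3}$ in frequency are those used for scalar Lipschitz metrics in [20] and by Koch–Smith–Tataru [13].

By taking adjoints we may assume that $\tau=t-s>0$. Set

$$
h=(\lambda\tau)^{-1/2},\qquad\Lambda=\lambda h.
$$

If $h>\frac1{16}$, then (6.3) follows from Bernstein's inequality. So assume $h\le\frac1{16}$. Since $\tau\le\lambda^{-1/3}$,

$$
\int_I\beta\le\lambda^{-1/3}\le h,\qquad\Lambda\ge\lambda^{2/3},\qquad\Lambda^{-1}=\tau h. \tag{7.1}
$$

Fix $y\in\mathbb R^3$. In this section $B(\zeta)$, $\mu_j$ and $\omega_j$ refer to the constant tensor $\tilde A(s,y)$.

### 7.1. A single wave packet

Choose $\psi\in C_c^\infty(\{|\xi|<1\})$ with $\int\psi=1$. Let $\frac1{16}\le|\zeta|\le16$ be a point where $\mu=\mu_j$ is differentiable. Write $\omega=\omega_j(\zeta)$, and let $e$ be a unit vector with $B(\zeta)e=\mu(\zeta)e$. Define

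$$
\hat f(\xi)=e^{-iy\cdot\xi}\,\psi\Big(\frac{\xi-\lambda\zeta}\Lambda\Big)\chi_2(\xi/\lambda)\,e,\qquad\phi(t')=S(t',s)f,\quad s\le t'\le t.
$$

**Lemma 7.1.** *For $0<\varepsilon<1$ and $v=(x-y)/\tau$,*
$$|\phi(t,x)|\le C_\varepsilon\Lambda^3\min\Big(1,\frac{h\omega}{|v-\nabla\mu(\zeta)|}\Big)^{1-\varepsilon}.$$

*Proof.* Put $\mathcal N=\Lambda^{3/2}$. The initial packet satisfies
$$\|(D-\lambda\zeta)^\gamma f\|\lesssim\Lambda^{|\gamma|}\mathcal N,\qquad\||x-y|f\|\lesssim\tau h\,\mathcal N.$$
We repeatedly use unitarity, Duhamel's formula, and the exact identities
$$[D_k,H]=(D_{x_k}p)^w,\qquad i[H,x_k]=(\partial_{\xi_k}p)^w.$$
All estimates below are uniform for $t'\in[s,t]$.

**Step 1: Spatial frequency.** For $|\gamma|\ge1$, the symbol $\partial_x^\gamma p$ has size $\lambda^{1+2(|\gamma|-1)/3}\beta(t')$. By (7.1),
$$\int_I\|(\partial_x^\gamma p)^w\|_{L^2\to L^2}\,dt'\lesssim\lambda^{2|\gamma|/3}\le\Lambda^{|\gamma|}.$$
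Commute $(D-\lambda\zeta)^\gamma$ through the equation and induct on $|\gamma|$. This gives

$$
\|(D-\lambda\zeta)^\gamma\phi\|\lesssim_\gamma\Lambda^{|\gamma|}\mathcal N. \tag{7.2}
$$

Since $\partial_\xi p$ has size $1$, commuting with $x-y$ also gives

$$
\||x-y|\phi\|\lesssim\tau\mathcal N. \tag{7.3}
$$

**Step 2: Comparison with the frozen symbol.** By (7.1), there is a time in $[s,t]$ at which $\beta\le h/\tau$. Join $(s,y)$ to $(t',x)$ by a path that moves in space only at this time. We obtain
$$|\tilde A(t',x)-\tilde A(s,y)|\lesssim h\Big(1+\frac{|x-y|}\tau\Big).$$
Let $p_0(\xi)=p(s,y,\xi)$. Then $p-p_0$ has size $\lambda h(1+|x-y|/\tau)$. Since $\lambda\tau\ge1$, (2.2) and (7.3) give
$$\|(H-p_0(D))\phi\|\lesssim\lambda h\mathcal N.$$
Moreover, $|p_0(\xi)-\lambda B(\zeta)|\lesssim|\xi-\lambda\zeta|$. Use (7.2), and repeat the argument for $\partial_\xi p$. For every constant matrix $C$, this yields

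$$
\|(\lambda^{-1}H-B(\zeta))C\phi\|+\big\|\big((\partial_{\xi_k}p)^w-\partial_kB(\zeta)\big)C\phi\big\|\lesssim h|C|\mathcal N. \tag{7.4}
$$

**Step 3: Temporal frequency.** We have
$$(\partial_{t'}+iH)(H-\lambda\mu)\phi=(\partial_{t'}H)\phi.$$
The right side has norm $O(\lambda h\mathcal N)$ in $L^1L^2$, by (7.1). At time $s$, (7.4) and $B(\zeta)f=\mu f$ give $\|(H-\lambda\mu)f\|\lesssim\lambda h\mathcal N$. Using (7.4) once more, we conclude that

$$
\|(\lambda^{-1}H-\mu)\phi\|+\|(B(\zeta)-\mu)\phi\|\lesssim h\mathcal N. \tag{7.5}
$$

**Step 4: Position.** Let $C_k,C_k',E_k$ be as in (5.1), and put
$$w_k=\big(x_k-y_k-(t'-s)\partial_k\mu(\zeta)\big)\phi+i\lambda^{-1}C_k\phi.$$
The correction plays the same role as in the mean position operator of Foldy and Wouthuysen [9]. We compute
$$(\partial_{t'}+iH)w_k=\big((\partial_{\xi_k}p)^w-\partial_k\mu\big)\phi-\lambda^{-1}(HC_k-C_kH)\phi.$$
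By (7.4) and (7.5), this equals
$$\big(\partial_kB-\partial_k\mu-(B-\mu)C_k\big)\phi+O_{L^2}(h\omega\mathcal N).$$
By (5.1), the main term is $C_k'(B-\mu)\phi+hE_k\phi$. By (7.5), it too is $O_{L^2}(h\omega\mathcal N)$.

Since $\lambda^{-1}=\tau h^2$, we have $\|w_k(s)\|+\lambda^{-1}\|C_k\phi\|\lesssim\tau h\omega\mathcal N$. Hence

$$
\big\||x-y-\tau\nabla\mu(\zeta)|\,\phi(t)\big\|\lesssim\tau h\omega\mathcal N. \tag{7.6}
$$

**Step 5: The pointwise bound.** Fix $x$, and set
$$g(z)=\Lambda^{-3}e^{-i\lambda\zeta\cdot z/\Lambda}\phi(t,x+z/\Lambda).$$
By (7.2), $\|g\|_{H^N}\lesssim_N1$ for every $N$.

Suppose that $|v-\nabla\mu|\ge2h$. On the ball of radius $\Lambda^{-1}=\tau h$ about $x$, the weight in (7.6) is then at least $\frac12\tau|v-\nabla\mu|$. In all cases we therefore have
$$\|g\|_{L^2(|z|<1)}\lesssim\min\Big(1,\frac{h\omega}{|v-\nabla\mu|}\Big).$$
For large $N$, the Gagliardo–Nirenberg inequality gives $|g(0)|\lesssim\|g\|_{L^2(|z|<1)}^{1-\varepsilon}\|g\|_{H^N}^\varepsilon$. This proves the lemma. ∎

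### 7.2. Superposition of wave packets

We have
$$\chi_2(\xi/\lambda)=h^{-3}\int_{\frac1{16}\le|\zeta|\le16}\psi\Big(\frac{\xi-\lambda\zeta}\Lambda\Big)\chi_2(\xi/\lambda)\,d\zeta.$$
For each $\zeta$, expand a constant vector in an orthonormal eigenbasis of $B(\zeta)$. By Lemma 7.1 and Hölder's inequality, the kernel of $S(t,s)\chi_2(D/\lambda)$ at $(x,y)$ is bounded by $C\lambda^3\sum_jJ_j^{1-\varepsilon}$, where
$$J_j=\int_{\frac1{16}\le|\zeta|\le16}\min\Big(1,\frac{h\omega_j(\zeta)}{|v-\nabla\mu_j(\zeta)|}\Big)d\zeta.$$

We estimate $J_j$ by (5.2).

- The region $|v-\nabla\mu_j|\le h$ contributes $O(h\log\frac1h)$, because $\omega_j\ge1$.
- Each dyadic region $|v-\nabla\mu_j|\simeq m$, with $h\le m\le1$, contributes $O(h\log\frac1h)$.
- The remaining region contributes at most $h\int\omega_j$. Since $\nabla\mu_j$ is bounded, (5.2) with $v=0$ shows that this is $O(h\log\frac1h)$.

Thus $J_j\lesssim h\log^2\frac1h$. The kernel is therefore bounded by
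$$C\lambda^3h^{1-2\varepsilon}=C\lambda^3(\lambda\tau)^{-\frac12+\varepsilon}.$$
Since $\chi_2(D/\lambda)$ is uniformly bounded on $L^\infty$, this proves Proposition 6.1. The proof of Theorem 1.3 is complete. ∎

## 8. Continuous dependence of solutions on initial data

Let $u_l[0]\to u[0]$ in $\mathcal H^s$, with all data satisfying (1.4). The sequences $(d_N)$ of Section 4.1 associated with $u_l[0]$ converge in $\ell^2$, so their tails are uniformly small. By (4.1),
$$\sup_l\|(u_l-u_l^N)[\cdot]\|_{L^\infty_t\mathcal H^s}+\|(u-u^N)[\cdot]\|_{L^\infty_t\mathcal H^s}\longrightarrow0\qquad(N\to\infty).$$

For fixed $N$, (3.5) gives $u_l^N[\cdot]\to u^N[\cdot]$ in $C_t\mathcal H^1$, and (3.4) gives a uniform bound in $C_t\mathcal H^{s+1}$. By interpolation, the convergence holds in $C_t\mathcal H^s$.

Letting first $l\to\infty$ and then $N\to\infty$ proves property (4). This completes the proofs of Theorems 1.1 and 1.2. ∎
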